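# Linear independence of dilogarithms at all reciprocal integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $1$, $\mathrm{Li}_1(1/w)$, $\mathrm{Li}_2(1/w)$ and $\mathrm{Li}_2(1/(1-w))$ are linearly independent over $\mathbb Q$ for every integer $w\ge2$. This was known for $w\ge9$. The case $w=2$ says that $1,\log2,\log^22,\pi^2$ are linearly independent. We also lower the known denominator thresholds for the irrationality of $\mathrm{Li}_2(a/b)$, and prove the independence of $1,\mathrm{Li}_1(a/b),\mathrm{Li}_2(a/b)$ in the larger range.

## 1. Introduction

Let $\mathrm{Li}_k(z)=\sum_{j\ge1}z^j/j^k$, continued analytically to real $z<1$. Thus $\mathrm{Li}_1(z)=-\log(1-z)$.

### Previous results

Hata [H] proved that $\mathrm{Li}_2(1/s)$ is irrational for integers $s\ge7$ and $s\le-5$. Rhin and Viola [RV1] added $s=6$, and Prellberg [P] added $s=-4,5,-3$. After Fauzan's determinant proof of the irrationality of $\zeta(5)$ [F], Q. Tang [T] treated $\mathrm{Li}_2(1/2)$, and Liu [Li] treated $\mathrm{Li}_2(1/s)$ for all integers $s\ne0,1$. I quote these two formal developments from the accounts in [La, TZ].

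For general rational points, put $C_0=4e^4/27=8.088\ldots$. Tan and Zhang [TZ] proved that $\mathrm{Li}_2(a/b)$ is irrational for $b>C_0|a|^3$. For $a<0$ their threshold is lower by about $|a|/3$. Their thresholds for small $|a|$ are listed below.

Less is known about linear independence. Rhin and Viola [RV2] proved it for $1,\mathrm{Li}_1(z),\mathrm{Li}_2(z)$ at suitable rational $z$, including $z=1/s$ with $s\le-5$. Viola and Zudilin [VZ] proved the following statement for $w\ge9$. We obtain the complete range.

### New results

**Theorem 1.** *For every integer $w\ge2$, the numbers*
$$1,\qquad \mathrm{Li}_1\Big(\frac1w\Big),\qquad \mathrm{Li}_2\Big(\frac1w\Big),\qquad \mathrm{Li}_2\Big(\frac1{1-w}\Big)$$
*are linearly independent over $\mathbb Q$.*

To my knowledge all the cases $2\le w\le8$ are new. The cases $w=4,5$ strengthen the main theorem of [P]. The full statement strengthens Liu's theorem on reciprocal integers.

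By Landen's identity, the last number may be replaced by $\log^2(1-1/w)$. Since $\mathrm{Li}_2(-1)=-\pi^2/12$ and $\mathrm{Li}_2(1/2)=\pi^2/12-\frac12\log^22$, the case $w=2$ gives:

**Corollary.** *The numbers $1,\ \log2,\ \log^22,\ \pi^2$ are linearly independent over $\mathbb Q$.*

**Theorem 2.** *Let $a\neq0$ and $b>0$ be integers. Then $1,\mathrm{Li}_1(a/b),\mathrm{Li}_2(a/b)$ are linearly independent over $\mathbb Q$ whenever*
$$b\ \ge\ C_0|a|^3-3|a|^{27/11}.$$
*For $2\le|a|\le8$ it suffices that $b\ge B(|a|)$, with $B$ as in the table. The conclusion also holds for $a/b=2/11$.*

| $\lvert a\rvert$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|
| $B$, both signs | 13 | 36 | 88 | 190 | 370 | 660 | 1120 |
| [TZ], $a>0$ | 12 | 54 | 168 | 418 | 1038 | 2233 | 4142 |
| [TZ], $a<0$ | 16 | 60 | 178 | 434 | 1058 | 2256 | 4138 |

Together the two theorems cover all the ranges of [TZ], apart from the classical point $z=1$. They also give further irrational values, such as $\mathrm{Li}_2(2/11)$, $\mathrm{Li}_2(-2/13)$ and $\mathrm{Li}_2(\pm3/37)$. The leading constant $C_0$ is not improved.

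### Method

A linear relation produces a family of functions with rational Taylor coefficients at one point. We compare the size and the denominator of a determinant of these coefficients.

The use of large determinants follows Zudilin [Z] and Fauzan [F]. Logarithmic energy estimates for them appear in [F, T, Li]. When only one dilogarithm is present (Section 5), our determinant is essentially of the Hankel type used in [T, Li, TZ], with other parameters. The main new ingredients are the kernel (2), which treats two dilogarithms at once, and two closed-form determinant bounds. No computer certificate is needed.

Throughout, $H_k=\sum_{j\le k}1/j$, $x_+=\max(x,0)$, and $V(t)=\prod_{k<l}(t_l-t_k)$.

## 2. The construction

Let $z=a/b$ be in lowest terms with $0<|a|<b$, and put $w=1/z$. Suppose that there are integers $\beta,\delta,\gamma$, not all zero, with
$$\xi:=\beta\,\mathrm{Li}_1(1/w)-\delta\,\mathrm{Li}_2(1/w)+\gamma\,\mathrm{Li}_2(1/(1-w))\in\mathbb Z.\tag{1}$$
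Since $\log(1-z)$ is irrational, $(\delta,\gamma)\ne(0,0)$. Both theorems are proved by contradicting (1). For Theorem 2 we take $\gamma=0$.

Let $s$ vary in the component of $\mathbb R\setminus[0,1]$ containing $w$. Put
$$g(x)=\beta+\delta\log x+\gamma\log(1-x),\qquad G(s)=\delta\log\frac sw+\gamma\log\frac{s-1}{w-1},\qquad \ell(s)=\log\frac s{s-1}.$$
For a polynomial $A$ define
$$R_A(s)=\int_0^1A(x)\,\frac{g(x)-G(s)}{s-x}\,dx.\tag{2}$$
For $A=1$ this is
$$F(s)=(\beta-G)\ell-\delta\,\mathrm{Li}_2(1/s)+\gamma\,\mathrm{Li}_2(1/(1-s)).$$
The two dilogarithms have derivatives $-\ell/s$ and $\ell/(s-1)$. Hence
$$F(w)=\xi,\qquad F'=(\beta-G)\ell'=\frac{G-\beta}{s(s-1)}.\tag{3}$$
Since $\int_0^1x^{k-1}g(x)\,dx=\beta/k-\delta/k^2-\gamma H_k/k$, we also have
$$R_{x^i}(s)=s^iF(s)+\sum_{k=1}^is^{i-k}\Big(\frac{G(s)-\beta}k+\frac\delta{k^2}+\frac{\gamma H_k}k\Big).\tag{4}$$
So $G$, $F$ and all the $R_{x^i}$ have rational Taylor coefficients at $w$.

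Fix an integer $\nu\ge0$. Let $h=2m$ be a large even integer, and put
$$N=\nu h,\qquad n=2N+h.$$
All asymptotics are for $h\to\infty$ with the other data fixed. Let $M$ be the rational matrix
$$M_{ij}=\frac1{j!}R_{x^i}^{(j)}(w),\qquad 0\le i<n,\quad 0\le j\le h+2.$$

Call a rational $h\times n$ matrix $U$ *admissible* if it has rank $h$ and each row, read as a polynomial $A=\sum_iU_{ri}x^i$, satisfies
$$\int_0^1x^kA(x)\,dx=\int_0^1x^kA(x)g(x)\,dx=0\qquad(0\le k<N).\tag{5}$$
For $\nu=0$ condition (5) is empty.

Nonvanishing comes from a Wronskian argument of Shidlovsky's type.

**Lemma 1.** *If $U$ is admissible, then $UM$ has rank $h$.*

*Proof.* Let $A\ne0$ have degree less than $n$ and satisfy (5). We must show that $R_A$ vanishes at $w$ to order at most $h+2$.

Put $S(s)=\int_0^1A(x)(s-x)^{-1}dx$. By (4) there are polynomials $B,C$ with $R_A=AF+B(G-\beta)+C$ and $S=A\ell-B$. Thus $(A,-S,R_A)=(A,B,C)\Phi$, where
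$$\Phi=\begin{pmatrix}1&-\ell&F\\0&1&G-\beta\\0&0&1\end{pmatrix},\qquad \Phi'=\begin{pmatrix}0&-\ell'&0\\0&0&G'\\0&0&0\end{pmatrix}\Phi .$$
Let $\mathcal W$ be the Wronskian of $A,-S,R_A$. We have $\det\Phi=1$, and $\ell',G'$ are rational with denominator $s(s-1)$. Therefore $s^3(s-1)^3\mathcal W$ is a polynomial.

This polynomial is nonzero. Indeed, suppose $c_1A-c_2S+c_3R_A=0$ with constants $c_i$. Then
$$c_3F-c_2\ell=r_1(G-\beta)+r_2,$$
where $r_1=-c_3B/A$ and $r_2$ is rational. Differentiation shows that $(c_3\ell'+r_1')(G-\beta)$ is rational. The function $G$ is not rational, because $G'$ has a nonzero residue. So $c_3\ell'+r_1'=0$, and taking the residue at $0$ gives $c_3=0$. Then $c_2\ell$ is rational, so $c_2=0$, and finally $c_1=0$.

By (5), both $S$ and $R_A+GS$ are holomorphic at infinity and are $O(|s|^{-N-1})$. Each differentiation gains a factor $|s|^{-1}$, so
$$\mathcal W=O\big(|s|^{(n-1)-2(N+1)-3}\log|s|\big)=O\big(|s|^{h-6}\log|s|\big).$$
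Our polynomial therefore has degree at most $h$. Hence $\operatorname{ord}_wR_A-2\le\operatorname{ord}_w\mathcal W\le h$. ∎

Below, $J$ always denotes an $h$-element subset of $\{0,\dots,h+2\}$, and a subscript $J$ selects those columns. The next lemma shows that the three spare columns are harmless.

**Lemma 2.** *Let $q_j(t)=\prod_{r=1}^j(t+c_r)$ with $|c_r|\le h+2$. For all $t_1,\dots,t_h\in\mathbb C$,*
$$\big|\det(q_j(t_l))_{l\le h,\,j\in J}\big|\le e^{O(h\log h)}\,|V(t)|\prod_l(1+|t_l|)^3.$$

*Proof.* We may assume that the $t_l$ are distinct. Put $\Pi=\prod_l(t-t_l)$. The kernel of the $h\times(h+3)$ matrix $(q_j(t_l))$ is spanned by the coordinate vectors of $\Pi,t\Pi,t^2\Pi$ in the basis $(q_j)$.

Up to signs and a common factor, the maximal minors of the matrix are the complementary $3\times3$ minors of these vectors. Taking $J=\{0,\dots,h-1\}$ shows that the factor is $\pm V(t)$.

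Finally, $(t-y)q_j=q_{j+1}-(y+c_{j+1})q_j$. So multiplication by $t-y$ multiplies the $\ell^1$-norm of the coordinates by at most $h+3+|y|$. ∎

## 3. Denominators

Put $\tau_0=4/3$, and $\tau_\nu=4\nu+1$ for $\nu\ge1$. Put $\chi=1/3$ if $\gamma\ne0$, and $\chi=1/4$ if $\gamma=0$.

**Lemma 3.** *The $h\times h$ minors of $M$ have a common denominator $D$ with*
$$\frac{\log D}{h^2}\le\tau_\nu+2\nu\log|a|+\frac13\log b+\chi\log(b-a)+o(1).$$

*Proof.* Let $\Delta$ be such a minor. All the estimates below are uniform in $\Delta$.

**(i) Primes $p\nmid ab(b-a)$.** Here $w$ and $w-1$ are $p$-adic units. For $j\geq1$, the $j$th Taylor coefficient of $G$ lies in $j^{-1}\mathbb Z_p$. By (3), that of $F$ is a $\mathbb Z_p$-combination of $1/j$ and the numbers $1/(jk)$ with $1\le k<j$.

Thus (4) gives $v_p(M_{ij})\ge-2\lfloor\log(n+2)/\log p\rfloor$. The primes $p\le\sqrt{n+2}$ therefore contribute $o(h^2)$ to $\log D$.

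For $p>\sqrt{n+2}$, the same formulas give
$$v_p(M_{ij})\ge-2\ \text{ for all }i,j,\qquad v_p(M_{ij})\ge-\lfloor j/p\rfloor\ \text{ if }i<p.$$
Consider the power of $p$ in the denominator of one term of the expansion of $\Delta$. The rows $i\ge p$ contribute at most $2(n-p)_+$.

The rows $i<p$ contribute at most $(h+3-p)_+$. If $2p>h+2$, this follows by counting the columns $j\ge p$. Otherwise, count $1$ for each of the at most $p$ rows, and $1$ more for each of the $h+3-2p$ columns $j\ge2p$. Hence
$$-v_p(\Delta)\le\min\{2h,\ 2(n-p)_++(h+3-p)_+\}.$$
By the prime number theorem, these primes contribute at most
$$h^2\int_0^\infty\min\{2,\ 2(2\nu+1-x)_++(1-x)_+\}\,dx+o(h^2)=\tau_\nu h^2+o(h^2).$$

**(ii) Primes $p\mid a$.** Put $s=w(1+u)$, so that $[u^j]R_{x^i}=w^jM_{ij}$. We have
$$G=\delta\log(1+u)+\gamma\log\Big(1+\frac{bu}{b-a}\Big),\qquad \frac{dF}{du}=\frac{a(G-\beta)}{(1+u)(b-a+bu)}.$$
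By (4), $v_p(M_{ij})\ge(j-i)v_p(a)-O(\log h)$. In any $h\times h$ minor, $\sum i-\sum j\le(n-h)h$. Therefore
$$v_p(\Delta)\ge-2\nu h^2v_p(a)-O(h\log h).$$

**(iii) Primes $p\mid b$.** Keep $s=w(1+u)$. Put $L=\log(1+u)$ and $e=v_p(w)=v_p(b)>0$. Let $\mathcal C_\rho\subset\mathbb Q_p[[u]]$ consist of the sums
$$\sum_{k\ge0}\ \sum_{0\le r<\rho}c_{kr}s^kL^r$$
in which $|c_{kr}|_p$ grows at most polynomially in $k$. These sums converge coefficientwise.

The space $\mathcal C_\rho$ contains the constants and is stable under multiplication by $1/(1-s)$. The derivation $\vartheta=(1+u)\,d/du$ satisfies
$$\vartheta(s^kL^r)=ks^kL^r+rs^kL^{r-1}.$$
So every $\vartheta$-primitive of an element of $\mathcal C_\rho$ lies in $\mathcal C_{\rho+1}$.

In $\mathbb Q_p[[u]]$ we have
$$G=\delta L+\gamma\sum_{k\ge1}\frac{w^k-s^k}k,\qquad \vartheta F=\frac{\beta-G}{1-s}.$$
The first identity holds because its two sides have the same derivative and vanish at $u=0$. Thus $G\in\mathcal C_2$ and $F\in\mathcal C_3$. By (4),
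$$w^jM_{ij}=\sum_{k\ge0}\sum_{r=0}^2c_{ikr}w^k\cdot[u^j]\big((1+u)^kL^r\big),\qquad v_p(c_{ikr})\ge-O(\log(k+n)).$$
Here $v_p(c_{ikr}w^k)\ge e\min(k,n)-O(\log h)$, and the last factor has valuation at least $-O(\log h)$.

Apply the Cauchy–Binet formula to this convergent factorization. Each term uses $h$ distinct pairs $(k,r)$, so each value of $k$ occurs at most three times. Every $h\times h$ minor of $(w^jM_{ij})$ therefore has valuation at least
$$e\sum_{t=0}^{h-1}\lfloor t/3\rfloor-O(h\log h)=\frac{eh^2}6-O(h\log h).$$
Removing the factors $w^j$ costs $eh^2/2+O(h)$. Hence $v_p(\Delta)\ge-eh^2/3-O(h\log h)$.

**(iv) Primes $p\mid b-a$.** Repeat (iii) with $\tilde s=1-s=(1-w)(1+u)$ in place of $s$, and with $e=v_p(b-a)$. The roles of $\delta$ and $\gamma$ are exchanged, and $\vartheta F=(G-\beta)/(1-\tilde s)$. This gives the same bound.

If $\gamma=0$, then $G\in\mathcal C_1$ and $F\in\mathcal C_2$. Each $k$ now occurs at most twice, and the constant $\frac12-\frac16$ becomes $\frac12-\frac14$. ∎

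Let $\mathfrak c(U)$ be the positive generator of the $\mathbb Z$-module spanned by the maximal minors of $U$. By Cauchy–Binet, $\det(UM)_J\in\mathfrak c(U)D^{-1}\mathbb Z$. For admissible $U$, Lemma 1 therefore gives
$$\max_J|\det(UM)_J|\ \ge\ \mathfrak c(U)/D.\tag{6}$$

## 4. Proof of Theorem 1

Take $a=1$, $b=w\ge2$ and $\nu=0$, so that $n=h$. Let $U$ be the identity matrix. Put
$$\kappa=(\sqrt w+\sqrt{w-1})^2,\qquad\text{so that}\quad \kappa+\kappa^{-1}=4w-2,\quad \kappa-\kappa^{-1}=4\sqrt{w(w-1)}.$$

**Proposition 4.** *Uniformly in $J$, we have $\log|\det M_J|\le(E+o(1))n^2$, where*
$$E=\tfrac14\log w-\log\kappa-\tfrac23\log(1-\kappa^{-2}).$$

*Proof.* **Step 1: a multiple integral.** We use the variables
$$X=\frac{w-1}{w-x},\qquad Y=\frac{w-1}{w-y}.$$
The interval $0\le x\le1$ corresponds to $X\in\Lambda=[1-1/w,\,1]$.

Fix $0<\eta<1/2$. Let $\Gamma$ consist of three paths in the $Y$-plane: the segment $[0,1-1/w]$, and the two polygonal paths from $1-1/w$ to $1$ through $1-1/(2w)\pm\mathrm i\eta$. In the $y$-plane these are the ray $(-\infty,0]$ and two paths from $0$ to $1$, one in each half-plane.

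For $0<x<1<s$, the integrals of $(s-x)\,dy/((x-y)(s-y))$ along these paths are
$$\log\frac sx\qquad\text{and}\qquad\log\frac{s-1}{1-x}-\log\frac sx\pm\mathrm i\pi .$$
The function $g(x)-G(s)$ is a linear combination of these three with constant coefficients. So there is a function $c$, constant on each path, such that
$$R_A(s)=\int_0^1\!\!\int\frac{A(x)\,c\;dy\,dx}{(x-y)(s-y)}.$$
Expanding at $s=w$ and changing variables gives
$$M_{ij}=(1-w)^{-j}\int_\Lambda\int_\Gamma\frac{x^i\,Y^j\,c}{X\,(X-Y)}\,dY\,dX .$$
This converges absolutely, because $\Gamma$ meets $\Lambda$ only at its endpoints and at nonzero angles.

Apply Andréief's identity (the integral form of Cauchy–Binet) in both variables. Then use Lemma 2 with $q_j(t)=t^j$, together with
$$V(x)=(w-1)^{n(n-1)/2}\,V(X)\prod_kX_k^{1-n}.$$
The powers of $w-1$ cancel up to a factor $e^{O(n)}$. We obtain
$$|\det M_J|\le e^{O(n\log n)}\int_{\Lambda^n}\int_{\Gamma^n}|V(X)|\cdot|V(Y)|\cdot\frac{|V(X)V(Y)|}{\prod_{k,l}|X_k-Y_l|}\cdot\prod_kX_k^{-n}\ |dY|\,dX.\tag{7}$$
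The third factor is the modulus of the Cauchy determinant $\det(1/(X_k-Y_l))$.

**Step 2: an energy inequality.** For a compactly supported signed measure $\sigma$, write
$$P^\sigma(t)=\int\log|t-t'|\,d\sigma(t'),\qquad \mathcal E(\sigma)=\int P^\sigma d\sigma .$$
If $\sigma$ is a difference of two positive measures of finite energy and equal mass, then $\mathcal E(\sigma)\le0$ [ST, Lemma I.1.8].

Take at most $2n$ points $t_k$ in a fixed compact set, with signs $e_k=\pm1$ and radii $0<r_k\le\eta$. Assume that discs $|t-t_k|\le r_k$ of opposite signs are disjoint. Let $\sigma_*$ be a fixed difference of compactly supported positive measures with continuous potentials, of mass $n^{-1}\sum e_k$. Then
$$\sum_{k<l}e_ke_l\log|t_k-t_l|\le n\sum_ke_kP^{\sigma_*}(t_k)-\frac{n^2}2\mathcal E(\sigma_*)-\frac12\sum_k\log r_k+n^2\epsilon(\eta),\tag{8}$$
where $\epsilon(\eta)\to0$ as $\eta\to0$, independently of $n$ and of the points.

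To prove (8), let $\sigma$ put uniform mass $e_k/n$ on each circle $|t-t_k|=r_k$. For circles of unit mass, the self-energy is $\log r_k$. The mutual energy is at least $\log|t_k-t_l|$, with equality for disjoint discs. So the left side of (8) is at most
$$\tfrac12n^2\mathcal E(\sigma)-\tfrac12\sum_k\log r_k.$$
From $\mathcal E(\sigma-\sigma_*)\le0$ we get $\mathcal E(\sigma)\le2\int P^{\sigma_*}d\sigma-\mathcal E(\sigma_*)$. Uniform continuity of $P^{\sigma_*}$ on compact sets now gives (8).

**Step 3: comparison measures.** Parametrize $\Lambda$ by
$$X(\theta)=\frac{\kappa+\kappa^{-1}-2\cos\theta}{4w},\qquad0\le\theta\le\pi.$$
We have the classical expansions
$$\log|X(\theta)-X(\theta')|=-\log(4w)-2\sum_{k\ge1}\frac{\cos k\theta\cos k\theta'}k,\qquad \log X(\theta)=\log\frac\kappa{4w}-2\sum_{k\ge1}\frac{\cos k\theta}{k\kappa^k}.$$
Let $\mu_1$ be the probability measure on $\Lambda$ given by
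$$d\mu_1=\Big(1+\frac43\sum_{k\ge1}\kappa^{-k}\cos k\theta\Big)\frac{d\theta}\pi .$$
The bracket is $\frac13$ plus $\frac23$ of a Poisson kernel, so it is positive. Since $\int\cos k\theta\,d\mu_1=\frac23\kappa^{-k}$, the expansions give
$$\tfrac32P^{\mu_1}(X)-\log X=-\tfrac12\log(4w)-\log\kappa\quad(X\in\Lambda),\qquad \mathcal E(\mu_1)=-\log(4w)+\tfrac89\log(1-\kappa^{-2}).\tag{9}$$

Let $\omega$ be the arcsine measure on $[0,1]$, so that $P^\omega=-\log4$ on $[0,1]$. Put $\mu_2=(\mu_1+\omega)/2$. These measures have densities in $L^{3/2}(\mathbb R)$, so their potentials are continuous on $\mathbb C$.

**Step 4: the estimate.** Apply (8) to the first three factors in (7):

- to $|V(X)|$, with $\sigma_*=\mu_1$ and all radii $\eta$;
- to $|V(Y)|$, with $\sigma_*=\mu_2$ and all radii $\eta$;
- to the Cauchy determinant, with $\sigma_*=\mu_1-\mu_2$, sign $+$ and radius $\eta\operatorname{dist}(X_k,\Gamma)$ at $X_k$, and sign $-$ and radius $\eta\operatorname{dist}(Y_l,\Lambda)$ at $Y_l$.

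In the last application, discs of opposite signs are disjoint because $\eta<1/2$. The functions $\operatorname{dist}(X,\Gamma)^{-1/2}$ and $\operatorname{dist}(Y,\Lambda)^{-1/2}$ are integrable on $\Lambda$ and $\Gamma$ respectively. So the radii contribute only $e^{O_\eta(n)}$ to the integral.

Apart from the radii and the errors $n^2\epsilon(\eta)$, the logarithm of the integrand is at most
$$n\sum_k\big(2P^{\mu_1}(X_k)-P^{\mu_2}(X_k)-\log X_k\big)+n\sum_l\big(2P^{\mu_2}(Y_l)-P^{\mu_1}(Y_l)\big)-n^2Q,$$
where
$$Q=\tfrac12\big(\mathcal E(\mu_1)+\mathcal E(\mu_2)+\mathcal E(\mu_1-\mu_2)\big)=\tfrac34\mathcal E(\mu_1)-\tfrac14\log4 .$$
By (9), each term of the first sum equals $-\frac12\log w-\log\kappa$, and
$$-Q=\log4+\tfrac34\log w-\tfrac23\log(1-\kappa^{-2}).$$
Each term of the second sum equals $P^\omega(Y_l)$, which tends to $-\log4$ uniformly as $\eta\to0$. These three constants add up to $E$. Let $n\to\infty$ and then $\eta\to0$. ∎

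By (6), Lemma 3 and Proposition 4,
$$0\le\frac43+\frac13\log\big(w(w-1)\big)+E=\frac1{12}\log\frac{(e/2)^{16}\,w^3}{\kappa^4}.$$
Now $(e/2)^{16}<1.36^{16}<137$. On the other hand,
$$\frac{\kappa^4}{w^3}=w\big(1+\sqrt{1-1/w}\big)^8$$
increases with $w$, and at $w=2$ it equals $(577+408\sqrt2)/8>144$. The logarithm is therefore negative. This contradiction proves Theorem 1. ∎

## 5. Proof of Theorem 2

Now let $\gamma=0$ and let $\nu\ge0$ be arbitrary. Put $K=N+m=n/2$ and $\mathrm{sf}(k)=\prod_{0\le j<k}j!$. Define
$$W(t)=\frac{\big(t(t-1)\cdots(t-N+1)\big)^2}{(t+1)(t+2)\cdots(t+n)}.$$
Define the matrix $U$ by the partial fractions
$$t^rW(t)=\sum_{i=0}^{n-1}\frac{U_{ri}}{t+i+1}=\int_0^1x^t\sum_iU_{ri}x^i\,dx\qquad(0\le r<h).$$
It is admissible, because $W$ has double zeros at $0,\dots,N-1$.

### 5.1 A common divisor

Put $c_0=\prod_{r=0}^{h-1}N!^2/(2N+r)!$.

**Lemma 5.** $\ \log\mathfrak c(U)\ge\log c_0+\frac{11}{24}H_\nu\,h^2+o(h^2)$.

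*Proof.* For $0\le r<h$, the function
$$\frac{(2N+r)!}{N!^2}\,W(t)\prod_{j=2N+r+2}^{n}(t+j)$$
has the integer residues $\pm\binom{2N+r}i\binom{N+i}i^2$. The product over $j$ is monic of degree $h-1-r$. This triangular change of basis shows that $\mathfrak c(U)/c_0$ is a positive integer. That settles the case $\nu=0$.

Let $1\le q\le\nu$, and let $p$ be a prime with $d:=qp-N\in(0,h/2]$. Then $p>h$, and $p^2>N+n$ for large $h$. The minor of $U$ on a column set $I$ is
$$\pm V(I)\prod_{i\in I}\varrho_i,\qquad \varrho_i=\frac{(N+i)!^2}{i!^3\,(n-1-i)!}.$$
If $i\equiv c\pmod p$ with $0\le c<p$, Legendre's formula gives
$$v_p(\varrho_i)=1-2\cdot\mathbf 1_{c<d}-\mathbf 1_{c<h-2d}.$$
If $k$ elements of $I$ lie in this class, they contribute at least $k\,v_p(\varrho_i)+\binom k2$ to the valuation. This is at least $-3$ when $v_p(\varrho_i)=-2$, at least $-1$ when $v_p(\varrho_i)=-1$, and nonnegative otherwise. Hence
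$$v_p(\mathfrak c(U))\ge-d-2\min(d,\,h-2d).$$
Since $v_p(c_0)=-2h+2d$, we get $v_p(\mathfrak c(U)/c_0)\ge\max(2h-5d,\,d)$.

Different values of $q$ give different primes, because $p>h$. By the prime number theorem, the primes belonging to $q$ contribute at least
$$\frac{h^2}q\int_0^{1/2}\max(2-5x,\,x)\,dx+o(h^2)=\frac{11h^2}{24q}+o(h^2)$$
to $\log(\mathfrak c(U)/c_0)$. ∎

### 5.2 The size of the determinant

Put
$$\alpha_0=\log2-\tfrac94\log3,\qquad \theta_0=1/\sqrt3,$$
and, for $\nu\ge1$,
$$\alpha_\nu=\nu\log\tfrac4{27}-\tfrac54\log3,\qquad\theta_\nu=2\nu+1 .$$

**Proposition 6.** *Uniformly in $J$,*
$$\frac1{h^2}\log\frac{|\det(UM)_J|}{c_0}\le\alpha_\nu+\Big(\nu+\frac34\Big)\log|z|-\theta_\nu\log\big(1-\sqrt{|z|}\big)+o(1).$$

*Proof.* **Step 1: a discrete sum.** Expand $1/(s-x)$ in (2) in powers of $1/s$, and put $s=w(1+u)$. Since $\partial_t(1+u)^{-t-1}=-(1+u)^{-t-1}\log(1+u)$, we find
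$$(UM)_{rj}=z^j\sum_{k\ge N}z^{k+1}\,(\beta+\delta\partial_t)\Big[t^rW(t)\binom{-t-1}j\Big]_{t=k}.$$
Let $q_j(t)=(t+1)\cdots(t+j)$. Andréief's identity gives
$$\det(UM)_J=\frac{\pm1}{h!}\prod_{j\in J}\frac{z^j}{j!}\sum_{k_1,\dots,k_h\ge N}\Big(\prod_lz^{k_l+1}(\beta+\delta\partial_{t_l})\Big)\Big[V(t)\det(q_j(t_l))\prod_lW(t_l)\Big]_{t_l=k_l}.$$
The square bracket is divisible by $V(t)^2$. If three of the $k_l$ coincide, it vanishes to order at least six in those variables, while the operator has order three in them. Such terms are zero.

We bound the remaining terms by Cauchy's formula on the circles $|t_l-k_l|=1/h$. This costs a factor $e^{O(h\log h)}$. On these circles, $|W(t_l)|=O(W(k_l))$.

Order the $k_l$ increasingly, so that $k_{l+2}>k_l$, and group them into consecutive pairs. For two non-adjacent pairs $x_1\le x_2<x_3\le x_4$ we have
$$(x_4-x_1)(x_3-x_2)\le(x_3-x_1)(x_4-x_2).$$
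Passing from these differences to the corresponding differences of the $t_l$ costs at most $(1+2/h)^{h^2}=e^{O(h)}$ in total. For indices $l'<l$ in the same pair or in adjacent pairs, use $|t_l-t_{l'}|\le k_l+1$. It follows that
$$|V(t)|\le e^{O(h)}\,V(k_1,k_3,\dots)^2\,V(k_2,k_4,\dots)^2\prod_l(k_l+1)^3 .$$
Together with Lemma 2 this gives
$$|\det(UM)_J|\le e^{O(h\log h)}\frac{|z|^{h^2/2}}{\mathrm{sf}(h)}Z^2,\qquad Z=\sum_{N\le e_1<\dots<e_m}V(e)^4\prod_{r=1}^m|z|^{e_r}W(e_r)(e_r+2)^9.\tag{10}$$

**Step 2: summation over partitions.** Write $e_{m+1-i}=K-i+\lambda_i$, where $\lambda$ is a partition with at most $m$ parts. For a cell $(i,j)$ of $\lambda$, let $c=j-i$ be its content and $\mathsf h$ its hook length. The hook-content formula [M, I.3, Examples 1 and 4] gives
$$V(e)=\mathrm{sf}(m)\prod_{\text{cells}}\frac{m+c}{\mathsf h}.$$
Also
$$\frac{W(k)}{W(k-1)}=\frac{k^3}{(k-N)^2(k+n)},$$
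and a cell of content $c$ corresponds to the step from $k-1$ to $k=K+c$. Finally, $\prod_r(e_r+2)^9\le e^{O(h\log h)}e^{9|\lambda|/K}$.

Put $y=(|z|e^{9/K})^{1/2}$, which is less than $1$ for large $h$. Bounding a sum of squares by the square of the sum, we obtain
$$Z\le e^{O(h\log h)}Z_0\Big(\sum_\lambda y^{|\lambda|}\prod_{\text{cells}}\frac{f(c)}{\mathsf h^2}\Big)^2,\tag{11}$$
where
$$Z_0=\mathrm{sf}(m)^4\prod_{k=N}^{K-1}|z|^kW(k),\qquad f(c)=\frac{(m+c)(K+c)^{3/2}}{(3K+c)^{1/2}}.$$

We use the identity
$$\sum_{\text{all }\lambda}y^{|\lambda|}\prod_{\text{cells}}\frac{(x_1+c)(x_2+c)}{\mathsf h^2}=(1-y)^{-x_1x_2}.\tag{12}$$
For positive integers $x_1,x_2$ this is Cauchy's identity for Schur functions [M, I.(4.3)]. Each coefficient in $y$ is a polynomial in $x_1,x_2$, so (12) holds for all complex $x_1,x_2$.

If $\nu\ge1$, use $f(c)\le(m+c)(K+c)$. With $x_1=m$ and $x_2=K$, the partitions with more than $m$ parts contribute zero to (12).

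If $\nu=0$, then $K=m$. For $c>-m$ put $\sigma=\sqrt{(m+c)/(3m+c)}\in(0,1)$. Then
$$f''(c)=\tfrac14(15\sigma-10\sigma^3+3\sigma^5)\le2.$$
Taylor's formula at $c=0$ gives
$$f(c)\le c^2+\frac{7m}{3\sqrt3}\,c+\frac{m^2}{\sqrt3}.$$
This quadratic has negative discriminant. Writing it as $(x_1+c)(x_2+c)$ therefore makes every term of (12) positive.

In both cases the sum in (11) is at most $(1-y)^{-\theta_\nu h^2/4}$. So
$$Z^2\le e^{o(h^2)}\,Z_0^2\,\big(1-\sqrt{|z|}\big)^{-\theta_\nu h^2}.\tag{13}$$

**Step 3: Stirling's formula.** The power of $|z|$ in $|z|^{h^2/2}Z_0^2$ is $(\nu+\frac34)h^2+O(h)$. Since $W(k)=k!^3/((k-N)!^2(k+n)!)$, the rest of $Z_0^2/(\mathrm{sf}(h)c_0)$ is
$$\frac{\mathrm{sf}(m)^4\,\mathrm{sf}(K)^6\,\mathrm{sf}(3N+h)^2\,\mathrm{sf}(2K)}{\mathrm{sf}(h)\,\mathrm{sf}(N)^6\,\mathrm{sf}(3K)^2\,\mathrm{sf}(2N)\,N!^{2h}}.\tag{14}$$
Put $\varphi(x)=\frac12x^2\log x-\frac34x^2$, with $\varphi(0)=\varphi'(0)=0$. Up to errors $O(h\log h)$,
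$$\log\mathrm{sf}(xh)=h^2\big(\varphi(x)+\tfrac12x^2\log h\big),\qquad \log N!^{2h}=2h^2\big(\varphi'(\nu)+\nu\log h\big).$$
The terms in $h^2\log h$ cancel in (14). Using $\varphi(kx)=k^2\varphi(x)+\frac12k^2x^2\log k$, we find that the logarithm of (14) is
$$h^2\Big(\nu\log\tfrac4{27}-\tfrac54\log3+\Psi(\nu)\Big)+O(h\log h),$$
where
$$\Psi(\nu)=18\varphi(\nu+\tfrac13)-8\varphi(\nu+\tfrac12)-10\varphi(\nu)-2\varphi'(\nu).$$
We have $\Psi(0)=\log\frac23$. For $\nu\ge1$, Taylor's formula with $\varphi'''(x)=1/x$ gives
$$\Psi(\nu)=\int_0^{1/2}\frac{(1-3t)_+^2-(1-2t)^2}{\nu+t}\,dt\le0 .$$
Combining this with (10) and (13) proves the proposition. ∎

### 5.3 Conclusion

By (6), Lemmas 3 and 5, and Proposition 6, a relation (1) with $\gamma=0$ forces $T_\nu\ge0$ for every $\nu\ge0$. Here
$$T_0=\frac43+\log2-\frac94\log3+\frac34\log|a|-\frac16\log b+\frac14\log(1-z)-\frac1{\sqrt3}\log\big(1-\sqrt{|z|}\big),$$
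and, for $\nu\ge1$,
$$\begin{aligned}T_\nu={}&\nu\log\frac{C_0|a|^3}b+1-\frac54\log3-\frac{11}{24}H_\nu+\frac34\log|a|-\frac16\log b\\&+\frac14\log(1-z)-(2\nu+1)\log\big(1-\sqrt{|z|}\big).\end{aligned}$$
It remains to find $\nu$ with $T_\nu<0$.

Cancelling a common factor of $a$ and $b$ decreases $T_\nu$, so we need not assume that they are coprime. Replacing $a$ by $-|a|$ does not decrease $T_\nu$. For fixed $a<0$, the function $T_\nu$ decreases in $b$. So it suffices to treat $a<0$ at the lower end of each range.

**The case $|a|=1$** follows from Theorem 1, with $w=b$ or $w=b+1$.

**The cases $2\le|a|\le8$.** At $a<0$ and $b=B(|a|)$, the values of $T_0$ to four decimals are:

| $\lvert a\rvert$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|
| $T_0$ | −0.0298 | −0.0020 | −0.0023 | −0.0041 | −0.0045 | −0.0026 | −0.0032 |

At $a/b=2/11$ we have $T_0<-0.05$. The general bound follows for these numerators, because
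$$B(|a|)<5|a|^3<C_0|a|^3-3|a|^{27/11}.$$

**The cases $A:=|a|\ge9$.** Put
$$\nu=\lfloor A^{6/11}\rfloor,\qquad \varepsilon=0.4\,A^{-6/11}<0.121,\qquad b_0=C_0A^3e^{-\varepsilon}.$$
Since $1-e^{-\varepsilon}\ge\varepsilon(1-\varepsilon/2)$, we have $b_0<C_0A^3-3A^{27/11}$. So it suffices to bound $T_\nu$ at the real number $b=b_0$. There
$$\begin{aligned}T_\nu={}&\Big(\nu+\frac16\Big)\varepsilon+\Big(1-\frac54\log3-\frac16\log C_0\Big)+\Big(\frac14\log A-\frac{11}{24}H_\nu\Big)\\&+\frac14\log(1+|z|)-(2\nu+1)\log\big(1-\sqrt{|z|}\big).\end{aligned}$$
We bound the five terms in order.

1. The first is less than $0.421$.
2. The second is less than $-0.721$.
3. The third is less than $-0.137$, because $H_\nu>\log(\nu+1)+0.3>\frac6{11}\log A+0.3$.
4. The fourth is less than $0.001$, because $\sqrt{|z|}<0.374/A$.
5. The fifth is less than $0.34$, because $-\log(1-\sqrt{|z|})<0.4/A$ and $(2\nu+1)/A<0.85$.

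Hence $T_\nu<-0.09$. This proves Theorem 2. ∎
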